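# Gabor systems on almost every lattice

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that for every nonzero $g\in L^2(\mathbb R^d)$, the Gabor system of $g$ is complete on almost every lattice of any given density at least one. In every dimension, the Gaussian and all Hermite functions generate frames on almost every lattice of density greater than one. For the Gaussian this solves a problem of Luef and Wang, with the optimal threshold. We also answer two questions of Gröchenig, Haimi and Romero: their completeness theorem holds on all lattices, and their conjecture on analytic windows fails at every non-integer density.

## 1. Introduction

For $z=(x,\xi)\in\mathbb R^{2d}$ put
$$\rho(z)f(y)=e^{2\pi i\xi\cdot(y-x/2)}f(y-x),\qquad \sigma(z,z')=\xi\cdot x'-x\cdot\xi'.$$
For a lattice $\Lambda\subset\mathbb R^{2d}$ of covolume $|\Lambda|$, let
$$\mathcal G(g,\Lambda)=\{\rho(\lambda)g:\lambda\in\Lambda\},\qquad \Lambda^\circ=\{z:\sigma(z,\Lambda)\subset\mathbb Z\}.$$
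Let $\varphi(y)=2^{d/4}e^{-\pi|y|^2}$. The space $X_v\cong SL(2d,\mathbb R)/SL(2d,\mathbb Z)$ of lattices of covolume $v$ carries an invariant probability measure. "Almost every lattice" refers to this measure.

If $\mathcal G(g,\Lambda)$ is complete, then $|\Lambda|\le1$ [Ri, RS]. Every such lattice admits some window generating a frame [Be]. The heuristic going back to von Neumann says more: a state occupies a unit cell of phase space, so density should suffice for a *prescribed* window.

### Previous results

**Completeness for $d=1$.** The Gaussian system is complete if $|\Lambda|\le1$ [BBGK, Pe]. Gröchenig, Haimi and Romero [GHR] extended this to windows $R(y)e^{-\gamma y^2}$, with $R$ a rational function or an exponential sum, on lattices $\alpha\mathbb Z\times\beta\mathbb Z$ with $\alpha\beta\le 1$ rational. They left the irrational case open. They also suggested that completeness holds whenever $\alpha\beta\le1$ and $g,\hat g$ decay exponentially.

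**Frames for $d=1$.** The Gaussian gives a frame exactly when $|\Lambda|<1$ [Ly, SW]. The rectangular frame sets of continuous integrable totally positive functions [TP] and of the first Hermite function [FP] were determined recently. Lemvig [Le] proved that a polynomial times a Gaussian gives a frame for all irrational $\alpha\beta<1$.

**Frames for $d\ge2$.** The Gaussian fails on some lattices with $|\Lambda|<1$ [GL2], and on some of them every Schwartz window fails [DLT]. Luef and Wang [LW, Problem A] asked whether the covolume decides the Gaussian frame property for almost all lattices. They proved that almost every lattice with
$$|\Lambda|<d!/d^d$$
gives a frame; see also [LTW]. This bound is exponentially small in $d$.

### New results

The first theorem assumes nothing about the window.

**Theorem 1.** *Let $d\ge1$, $0\ne g\in L^2(\mathbb R^d)$ and $0<v\le1$. Then $\mathcal G(g,\Lambda)$ is complete for almost every $\Lambda\in X_v$.*

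Let $\mathfrak H$ be the Siegel space of complex symmetric $d\times d$ matrices with positive definite imaginary part. For $Z\in\mathfrak H$ put $\varphi_Z(y)=e^{\pi i\,y\cdot Zy}$.

**Theorem 2.**

(a) *For $0<v<1$, the lattices $\Lambda\in X_v$ for which $\mathcal G(\varphi,\Lambda)$ is a frame form an open set of full measure.*

(b) *For every lattice $\Lambda$, the set $\Sigma(\Lambda)=\{Z:\mathcal G(\varphi_Z,\Lambda)\text{ is not a frame}\}$ is a closed complex analytic subset of $\mathfrak H$.*

(c) *If $d\geq 2$, $|\Lambda|<1$, and $\sigma|_{\Lambda\times\Lambda}$ is not a real multiple of an integer-valued form, then $\Sigma(\Lambda)\neq\mathfrak H$. Hence almost every Gaussian gives a frame on $\Lambda$.*

No Schwartz window gives a frame when $|\Lambda|\ge1$ [FK]. So (a) solves the problem of Luef and Wang. The threshold is $1$, rather than the value $d!/d^d$ proposed in [LW, Conjecture A]. Equivalently, almost every lattice of covolume less than one is a sampling set for the Fock space on $\mathbb C^d$.

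Identify $(x,\xi)$ with $x-i\xi\in\mathbb C^d$.

**Theorem 3.** *Let $d\ge2$ and $g=\sum_{a\in S}\rho(a)(p_a\varphi)\ne0$, where $S\subset\mathbb C^d$ is finite and the $p_a$ are polynomials. Let $\Gamma$ be the group generated by $S$. Suppose that*

1. *$\mathcal G(\varphi,\Lambda)$ is a frame;*
2. *every meromorphic function on $\mathbb C^d/\Lambda$ is constant;*
3. *$\Gamma\cap\Lambda^\circ=\{0\}$.*

*Then $\mathcal G(g,\Lambda)$ is a frame. For each $v<1$, these conditions hold for almost every $\Lambda\in X_v$. In particular, on almost every such lattice, every nonzero finite linear combination of Hermite functions generates a frame.*

The last theorem concerns individual lattices. Here $B$ is the Bargmann transform, recalled in Section 2.

**Theorem 4.** *Let $d=1$ and $|\Lambda|\le1$.*

(a) *$\mathcal G(g,\Lambda)$ is complete if $g(y)=R(y)e^{-\gamma y^2}$, where $\gamma>0$ and $R\ne0$ is an exponential polynomial or a rational function without real poles. It is also complete if $g\neq0$ and $|Bg(z)|\le C_\varepsilon e^{\varepsilon|z|^2}$ for every $\varepsilon>0$.*

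(b) *If $1/|\Lambda|\notin\mathbb N$, there are $g\ne0$ and $c,C>0$ with $|g(y)|+|\hat g(y)|\le Ce^{-cy^2}$ such that $\mathcal G(g,\Lambda)$ is incomplete.*

By (b), "almost every" cannot be dropped from Theorem 1, even under Gaussian decay.

### Method and credit

We measure the span of a Gabor system by its von Neumann dimension, as in [Ri, Be]. We show that in a holomorphic family of windows this dimension is generically maximal, even on the boundary of the parameter domain. The family $e^{\pi iw|y|^2}g(y)$, $\operatorname{Im}w\ge0$, links an arbitrary window to a narrow Gaussian. Ergodicity then brings the rescaled lattice close to a product lattice.

Lemma 5 is a comparison argument in the style of [RS]. Proposition 6 is modelled on the subharmonicity of the Fuglede–Kadison determinant [Br]. Density of symplectic orbits was used for packing problems on tori in [EV]. The use of lattice translates in Section 6 is related to the Wronskian method of [FP, Le], and Lemma 8 adapts the auxiliary function method of transcendence theory.

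## 2. Standard tools

For the following see [Fo, G1]. Write $k_z=\rho(z)\varphi$. Then
$$\int|\langle f,k_z\rangle|^2dz=\|f\|^2.\tag{1}$$
The Bargmann transform $Bf(z)=e^{\pi|z|^2/2}\langle f,k_z\rangle$ is unitary from $L^2(\mathbb R^d)$ onto the Fock space of entire functions in $L^2(e^{-\pi|z|^2}dz)$. It carries $\varphi$ to $1$ and $\rho(a)$ to
$$W_aF(z)=e^{\pi z\cdot\bar a-\pi|a|^2/2}F(z-a).$$
The dot product is bilinear, and $\sigma(a,z)=\operatorname{Im}(z\cdot\bar a)$. For entire $F$ and $t>0$ put
$$\|F\|_t=\sup_z|F(z)|e^{-\pi t|z|^2/2}.$$
The transform $B$ identifies the modulation space $M^\infty$ with $\{F:\|F\|_1<\infty\}$.

We use the following facts.

**(F1)** For $S\in Sp(2d,\mathbb R)$ there is a unitary $\mu(S)$ with $\mu(S)\rho(z)\mu(S)^{-1}=\rho(Sz)$. Up to scalars, the functions $\mu(S)\varphi$ are exactly the $\varphi_Z$. One can choose $S_Z$ continuously in $Z$ so that $\varphi_Z$ is a multiple of $\mu(S_Z)\varphi$ [Fo].

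**(F2)** For $d=1$, $\mathcal G(\varphi,\Lambda)$ is complete if $|\Lambda|\le1$, a frame if $|\Lambda|<1$, and a Riesz sequence if $|\Lambda|>1$ [BBGK, Pe, Ly, SW]. By taking tensor products, the same holds for $\Lambda=c\mathbb Z^{2d}$ in all dimensions.

**(F3)** For a Schwartz window, the set of lattices giving a frame is open [FK].

**(F4)** For a Schwartz window $g$, $\mathcal G(g,\Lambda)$ is a frame if and only if no nonzero $f\in M^\infty$ satisfies $\langle f,\rho(\lambda)g\rangle=0$ for all $\lambda\in\Lambda$ [G2].

**(F5)** Every closed noncompact subgroup of $SL(2d,\mathbb R)$ acts ergodically on $X_v$ [Mo].

**(F6)** If $u\not\equiv-\infty$ is plurisubharmonic on a domain and $c>0$, then the points where its Lelong number is at least $c$ form a closed analytic set [Si].

## 3. The dimension of a Gabor space

Let $P$ be the orthogonal projection onto the closed span $V(g,\Lambda)$ of $\mathcal G(g,\Lambda)$. It commutes with $\rho(\Lambda)$, so we may define
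$$\delta(g,\Lambda)=\int_{\mathbb R^{2d}/\Lambda}\|Pk_z\|^2\,dz.$$
The $k_z$ are unit vectors with dense span. Hence $\delta(g,\Lambda)\le|\Lambda|$, **with equality if and only if $\mathcal G(g,\Lambda)$ is complete.**

Write $\Lambda=M\mathbb Z^{2d}$ and $\Lambda_n=M\{0,\dots,n-1\}^{2d}$. Define
$$D_n(g):\ell^2(\Lambda_n)\to L^2,\qquad c\mapsto\sum_\lambda c_\lambda\rho(\lambda)g.$$
Its singular values $s_1\ge s_2\ge\cdots$ satisfy
$$\sum_j s_j^2=n^{2d}\|g\|^2.\tag{2}$$
Put $\nu_n(g,\varepsilon)=n^{-2d}\#\{j:s_j>\varepsilon\}$.

**Lemma 5.**

(a) *For every $\varepsilon>0$, $\limsup_n\nu_n(g,\varepsilon)\le\delta(g,\Lambda)$.*

(b) *If $b<\delta(g,\Lambda)$, there is $\varepsilon\in(0,1)$ such that $\nu_n(g,\varepsilon)>b$ for all large $n$.*

*Proof.* Write $D=D_n(g)$ and $Q=M[0,1)^{2d}$. Let $E$ be the spectral projection of $DD^*$ for $(\varepsilon^2,\infty)$. Then
$$E\le P,\qquad E\le\varepsilon^{-2}DD^*,\qquad\|(I-E)D\|\le\varepsilon.$$
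By (1), $n^{2d}\nu_n(g,\varepsilon)=\operatorname{rank}E=\int\|Ek_z\|^2dz$.

(a) Split the integral at $\Lambda_n+Q=nQ$:
$$\operatorname{rank}E\le n^{2d}\delta(g,\Lambda)+\varepsilon^{-2}\sum_{\lambda\in\Lambda_n}\int_{(nQ)^c}|\langle g,k_{z-\lambda}\rangle|^2dz.$$
The last sum is $o(n^{2d})$. This follows from (1), because the proportion of $\lambda\in\Lambda_n$ within any fixed distance of $(nQ)^c$ tends to zero.

(b) Fix $\eta>0$. By compactness of $\{Pk_z:z\in\overline Q\}$, there are a finite set $Y\subset\Lambda$ and a constant $C$ with the following property. Each $Pk_z$, $z\in Q$, is within $\eta$ of some $\sum_{\lambda\in Y}c_\lambda\rho(\lambda)g$ with $\|c\|_{\ell^2}\le C$.

If $z\in\lambda+Q$ and $\lambda+Y\subset\Lambda_n$, translation gives $\|(I-E)Pk_z\|\le\eta+C\varepsilon$. Therefore
$$\|Ek_z\|^2\ge\|Pk_z\|^2-(\eta+C\varepsilon)^2.$$
There are $(1+o(1))n^{2d}$ such $\lambda$, so
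$$\liminf_n\nu_n(g,\varepsilon)\ge\delta(g,\Lambda)-|\Lambda|(\eta+C\varepsilon)^2.$$
Choose $\eta$ small and then $\varepsilon$ small. ∎

We record four properties of $\delta$.

**(D1)** *$\delta(g,\Lambda)\le1$, with equality for Riesz sequences.* This is immediate from Lemma 5.

**(D2)** *$\delta(c\rho(z)g,\Lambda)=\delta(g,\Lambda)=\delta(\mu(S)g,S\Lambda)$ for $c\ne0$.* These operations preserve the singular values up to the factor $|c|$.

**(D3)** *$\delta$ is jointly lower semicontinuous in $g\in L^2$ and $\Lambda$.* Indeed,
$$\|Pk_{My}\|^2=\sup_c\Big(1-\Big\|k_{My}-\sum_{j\in\mathbb Z^{2d}}c_j\rho(Mj)g\Big\|^2\Big),$$
where $c$ is finitely supported. This is a supremum of continuous functions of $(g,M)$. Apply Fatou's lemma to $\delta=|\det M|\int_{[0,1]^{2d}}\|Pk_{My}\|^2dy$.

**(D4)** *If $\Lambda'=M\operatorname{diag}(m,1,\dots,1)\mathbb Z^{2d}$ with $m\in\mathbb N$, then $\delta(g,\Lambda)\le\delta(g,\Lambda')$.* The set $\Lambda_{mn}$ is a disjoint union of $m^{2d}$ translates of $\Lambda'_n$. Each corresponding block of $D_{mn}(g)$ is within $\varepsilon$ of an operator of rank $n^{2d}\nu_n'(g,\varepsilon)$, where $\nu'_n$ refers to $\Lambda'$. Hence $\nu_{mn}(g,m^d\varepsilon)\le\nu'_n(g,\varepsilon)$, and Lemma 5 applies.

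**Proposition 6.** *Fix $\Lambda$, and let $w\mapsto g_w\in L^2$ be holomorphic on a domain $U\subset\mathbb C^m$.*

(a) *For every $a$, the set $E_a=\{w\in U:\delta(g_w,\Lambda)\le a\}$ is a closed analytic subset of $U$.*

(b) *Suppose that $U$ is the upper half-plane and that $g_w$ is bounded and continuous on $U\cup\mathbb R$. Then for every $w_0\in U$,*
$$\delta(g_s,\Lambda)\ge\delta(g_{w_0},\Lambda)\quad\text{for almost every }s\in\mathbb R.$$

*Proof.* Suppose that $0\le a<\delta(g_{w_0},\Lambda)$. Choose $c>0$ with $b=a+3c<\delta(g_{w_0},\Lambda)$. Put $r_n=\lceil bn^{2d}\rceil$ and
$$u_n(w)=n^{-2d}\log\big\|\wedge^{r_n}D_n(g_w)\big\|=n^{-2d}\sum_{j\le r_n}\log s_j(D_n(g_w)).$$
The exterior power depends holomorphically on $w$, so $u_n$ is plurisubharmonic. By (2), the inequality $\log s\le s^2$, and Lemma 5(b),
$$u_n(w)\le\|g_w\|^2,\qquad u_n(w_0)\ge-C\quad\text{for large }n.\tag{3}$$

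We claim that if $\delta(g_{w_1},\Lambda)\le a$, then for all $w$,
$$\limsup_nu_n(w)\le\|g_w\|^2+c\log\frac{\|g_w-g_{w_1}\|}{\sqrt c}.\tag{4}$$
Put $h=\|g_w-g_{w_1}\|$ and fix $\varepsilon>0$. For large $n$, Lemma 5(a) shows that $D_n(g_{w_1})$ is within $\varepsilon$ of an operator of rank at most $(a+c)n^{2d}$. By (2), $D_n(g_w-g_{w_1})$ is within $h/\sqrt c$ of an operator of rank at most $cn^{2d}$. Thus
$$s_j(D_n(g_w))\le\varepsilon+h/\sqrt c\qquad\text{for }j>(a+2c)n^{2d}.$$
This covers $(c+o(1))n^{2d}$ of the indices $j\le r_n$. The other indices contribute at most $\|g_w\|^2$ to $u_n(w)$. Letting $n\to\infty$ and then $\varepsilon\to0$ proves (4). In case (b), the argument also applies to real $w,w_1$.

(a) We may assume $a\ge0$ and $E_a\neq U$. Given $w_0\notin E_a$, let $u$ be the upper semicontinuous regularization of $\limsup u_n$. By (3), it is plurisubharmonic and finite at $w_0$, so its Lelong number there is zero. By (4), its Lelong number is at least $c$ at every point of $E_a$.

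By (F6), some closed analytic set contains $E_a$ and omits $w_0$. So $E_a$ is an intersection of closed analytic sets, and is therefore analytic.

(b) Let $K=\sup\|g_w\|^2$, and let $\omega$ be harmonic measure on $\mathbb R$ at $w_0$. The Poisson inequality and (3) give, for large $n$,
$$\int(K-u_n)\,d\omega\le K-u_n(w_0)\le K+C.$$
The integrands are nonnegative. By (4) with $w=w_1=s$, they tend to $+\infty$ wherever $\delta(g_s,\Lambda)\le a$. By Fatou's lemma this set of $s$ is null. Let $a$ increase to $\delta(g_{w_0},\Lambda)$ along a sequence. If $\delta(g_{w_0},\Lambda)=0$, there is nothing to prove. ∎

## 4. Proof of Theorem 1

Almost every point is an $L^2$-Lebesgue point of $g$. By (D2) we may translate and normalize $g$ so that $0$ is such a point and $g(0)=2^{d/4}$. Put $h_r(y)=e^{-\pi|y|^2}g(y/r)$. By the Lebesgue point theorem for the Gaussian approximate identity,
$$\|h_r-\varphi\|^2=r^d\int e^{-2\pi r^2|y|^2}|g(y)-g(0)|^2dy\longrightarrow0\quad(r\to\infty).\tag{5}$$

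The family $g_w(y)=e^{\pi iw|y|^2}g(y)$ satisfies the hypotheses of Proposition 6(b). Consider the symplectic maps
$$A_r(x,\xi)=(rx,\xi/r),\qquad U_s(x,\xi)=(x,\xi+sx).$$
They are implemented by $f\mapsto r^{-d/2}f(\cdot/r)$ and by multiplication by $e^{\pi is|y|^2}$, respectively. By (D2),
$$\delta(g_{ir^2},\Lambda)=\delta(h_r,A_r\Lambda),\qquad\delta(g_s,\Lambda)=\delta(g,U_{-s}\Lambda).\tag{6}$$

Let $\Lambda_*=v^{1/(2d)}\mathbb Z^{2d}$. By (F2), $\delta(\varphi,\Lambda_*)=v$. By (F5), $A_2$ is ergodic on $X_v$. The ergodic theorem shows that for almost every $\Lambda$ there are $r_j\to\infty$ with $A_{r_j}\Lambda\to\Lambda_*$.

Fix such a $\Lambda$. Apply Proposition 6(b) at each point $ir_j^2$, and use (5), (6) and (D3). For almost every $s$ we obtain
$$\delta(g,U_{-s}\Lambda)\ge\sup_j\delta(h_{r_j},A_{r_j}\Lambda)\ge\delta(\varphi,\Lambda_*)=v.$$

The set $\mathcal B=\{\Lambda\in X_v:\delta(g,\Lambda)<v\}$ is Borel by (D3). By invariance of the measure and Fubini's theorem, its measure equals
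$$\int_{X_v}\int_0^1\mathbf 1_{\mathcal B}(U_{-s}\Lambda)\,ds\,d\Lambda=0.\qquad∎$$

## 5. Proof of Theorem 2

For the Gaussian, failure of the frame property forces incompleteness on every dilate $r\Lambda$ with $r>1$.

**Lemma 7.** *Let $r>1$ and let $\mathcal K$ be a compact set of lattices. There is $\eta>0$ such that*
$$\delta(\varphi,r\Lambda)\le|r\Lambda|-\eta$$
*whenever $\Lambda\in\mathcal K$ and $\mathcal G(\varphi,\Lambda)$ is not a frame.*

*Proof.* Choose $R$ and $0<\epsilon<1$ so that every lattice in $\mathcal K$ has covering radius at most $R$ and no nonzero vector of length at most $2\epsilon$.

By (F4), some entire $F$ with $\|F\|_1=1$ vanishes on $\Lambda$. After replacing $F$ by a suitable $W_\lambda F$, we have $|F(z_0)|\ge1/2$ for some $|z_0|\le R$.

The function $H(z)=F(z/r)$ vanishes on $r\Lambda$ and satisfies
$$\int|H(z)|^2e^{-\pi|z|^2}dz\le(1-r^{-2})^{-d}.$$
Thus $H=Bf$ for some nonzero $f\perp V(\varphi,r\Lambda)$. If $P$ projects onto $V(\varphi,r\Lambda)$, then
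$$1-\|Pk_z\|^2\ge\frac{|\langle f,k_z\rangle|^2}{\|f\|^2}\ge(1-r^{-2})^d|H(z)|^2e^{-\pi|z|^2}.$$
Integrate over the ball of radius $\epsilon$ about $rz_0$, which embeds in $\mathbb C^d/r\Lambda$. The submean inequality gives the lemma with
$$\eta=\tfrac14(1-r^{-2})^de^{-\pi(rR+1)^2}\operatorname{vol}\{|z|<\epsilon\}.\qquad∎$$

**Part (a).** Choose $r>1$ with $r^{2d}v\le1$. By Theorem 1, $\mathcal G(\varphi,r\Lambda)$ is complete for almost every $\Lambda\in X_v$. By Lemma 7 with $\mathcal K=\{\Lambda\}$, each such $\Lambda$ gives a frame. Openness is (F3).

**Part (b).** Let $U$ be a ball with compact closure in $\mathfrak H$. The lattices $S_Z^{-1}\Lambda$, $Z\in\overline U$, form a compact set. Let $\eta(r)$ be the corresponding constant in Lemma 7. Then
$$\Sigma(\Lambda)\cap U=\bigcap_{r>1}\{Z\in U:\delta(\varphi_Z,r\Lambda)\le|r\Lambda|-\eta(r)\}.$$
The inclusion $\subset$ follows from (F1), (D2) and Lemma 7. For the reverse inclusion, if $\mathcal G(\varphi_Z,\Lambda)$ is a frame, then $\mathcal G(\varphi_Z,r\Lambda)$ is complete for $r$ near $1$, by (F3).

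Since $Z\mapsto\varphi_Z$ is holomorphic, Proposition 6(a) shows that the intersection is analytic. Analyticity is a local property, so (b) follows.

**Part (c).** The group $Sp(2d,\mathbb R)$ is generated by unipotent one-parameter subgroups. By Ratner's orbit closure theorem [Ra], the closure of $Sp(2d,\mathbb R)\Lambda$ is a finite-volume orbit of a closed connected subgroup $L$ with $Sp(2d,\mathbb R)\subset L\subset SL(2d,\mathbb R)$. The $\mathfrak{sp}_{2d}$-module $\mathfrak{sl}_{2d}/\mathfrak{sp}_{2d}$ is irreducible, so $L$ is one of these two groups.

Suppose $L=Sp(2d,\mathbb R)$. The stabilizer of $\Lambda$ is then a lattice in $L$, and is Zariski dense by Borel's density theorem. Its invariant alternating forms therefore make up the line $\mathbb R\sigma$. In a basis of $\Lambda$, this line is defined by linear equations with integer coefficients. This contradicts the hypothesis.

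So the orbit is dense in $X_{|\Lambda|}$. By (F2) and (F3), $\mathcal G(\varphi,S\Lambda)$ is a frame for some symplectic $S$. By (F1), $\mathcal G(\varphi_Z,\Lambda)$ is a frame for some $Z$. Finally, a proper analytic subset of $\mathfrak H$ is null. ∎

## 6. Proof of Theorem 3

If $\mathcal G(g,\Lambda)$ is not a frame, (F4) gives a nonzero $\Lambda$-invariant space of entire functions. We show that condition 1 forces this space to satisfy a differential-difference equation, while conditions 2 and 3 forbid one.

Cauchy's estimates give, for $0<t'<t$ and fixed $\alpha,a,c$,
$$\sup_ze^{c|z|}\,|\partial^\alpha F(z+a)|\,e^{-\pi t|z|^2/2}\le C\|F\|_{t'}.\tag{7}$$
For vectors, $\|\cdot\|_t$ denotes the maximum over the components.

### 6.1. A lower bound on the number of controlling rows

**Lemma 8.** *Let $1<s<T<2$. There is $\theta=\theta(s,d)>0$ with the following property. Let $\Phi$ be an $N\times N$ matrix of entire functions such that $\det\Phi\not\equiv0$ and $\|\Phi_{ij}\|_t<\infty$ for all $t>1$. Let $\Phi'$ consist of $N'$ of its rows. If*
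$$\|\Phi H\|_T\le C\|\Phi'H\|_s$$
*for all polynomial vectors $H$, then $N'\ge\theta N$.*

*Proof.* For $F=\sum f_\alpha z^\alpha$ we use the Hilbert norms
$$[F]_t^2=t^d\int|F|^2e^{-\pi t|z|^2}dz=\sum_\alpha\frac{|f_\alpha|^2\,\alpha!}{(\pi t)^{|\alpha|}}.$$
They satisfy $\|F\|_t\le[F]_t\le C\|F\|_{t'}$ for $t'<t$.

Put $\varepsilon=(s-1)/4$. Translate the variable and multiply $\Phi$ on the right by a constant invertible matrix, so that $\Phi(0)=I$. By (7) and the hypotheses, the new matrix satisfies
$$[\Phi H]_2\le C[\Phi'H]_{1+3\varepsilon},\qquad[\Phi H]_{1+2\varepsilon}\le C[H]_\varepsilon.\tag{8}$$

Put $q=(1+2\varepsilon)/(1+3\varepsilon)$. Choose a positive integer $m$ with $q^m(2/\varepsilon)^2\le1/2$, and set $\theta=1/(2m^d)$. Suppose that $N'<\theta N$.

Let $\mathcal P_L$ be the space of polynomial vectors of degree at most $L$, with norm $[\cdot]_2$. Its dimension is $n_L=N\binom{L+d}d$. Define $\mathcal T:\mathcal P_L\to\mathcal P_L$ by letting $\mathcal TH$ be the Taylor polynomial of $\Phi H$ of degree $L$. Since $\Phi(0)=I$, the map $\mathcal T$ is unipotent, so $\det\mathcal T=1$.

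On $\mathcal P_L$ we have $[H]_\varepsilon\le(2/\varepsilon)^{L/2}[H]_2$. By (8),
$$\|\mathcal T\|\le C_1(2/\varepsilon)^{L/2},$$
with $C_1$ independent of $L$.

Now require $\Phi'H$ to vanish at $0$ to order at least $mL$. This imposes at most
$$N'\binom{mL+d}d\le N'm^d\binom{L+d}d\le n_L/2$$
linear conditions. For such $H$ we have $[\Phi'H]_{1+3\varepsilon}\le q^{mL/2}[\Phi'H]_{1+2\varepsilon}$. After enlarging $C_1$, (8) gives
$$[\mathcal TH]_2\le C_1q^{mL/2}(2/\varepsilon)^{L/2}[H]_2.$$
So at least half of the singular values of $\mathcal T$ obey this smaller bound. Therefore
$$1=|\det\mathcal T|^{2/n_L}\le C_1^2\big(q^m(2/\varepsilon)^2\big)^{L/2}\le C_1^2\,2^{-L/2},$$
which is false for large $L$. ∎

### 6.2. Invariant spaces satisfy no equation

Identify $\Gamma$ with $\mathbb Z^r$, and put $\mathcal I=\Gamma\times\mathbb N_0^d$. Order the pairs $(a,\alpha)$ first lexicographically by $a$, then by $|\alpha|$, then lexicographically by $\alpha$. This total order $\prec$ is compatible with addition. For $\iota=(a,\alpha)$ write
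$$\Delta_\iota F(z)=(\partial^\alpha F)(z+a).$$

**Lemma 9.** *Assume conditions 2 and 3 of Theorem 3. Let $K\ne\{0\}$ be a space of entire functions invariant under all $W_\lambda$, $\lambda\in\Lambda$. Then no nontrivial finite relation $\sum_\iota\ell_\iota\Delta_\iota F=0$, with coefficients meromorphic on $\mathbb C^d$, holds for all $F\in K$.*

*Proof.* Suppose there is one. Take a finite set $\mathcal I'\subset\mathcal I$ that contains its support and is closed under decreasing the entries of $\alpha$. Among nontrivial relations supported in $\mathcal I'$, choose one whose largest index $(a_*,\alpha_*)$ is minimal. Normalize the corresponding coefficient to be $1$.

This relation is unique, since the difference of two distinct ones would contradict minimality. Write it as
$$\sum_a\ell_a(z,\partial)F(z+a)=0,$$
where each $\ell_a(z,\zeta)$ is a polynomial in $\zeta$.

Apply the relation to $W_\lambda F$ and evaluate at $z+\lambda$. After dividing by a common exponential factor, we get a relation supported in $\mathcal I'$ with the same leading term. Uniqueness gives
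$$\ell_a(z,\zeta)=e^{\pi(a-a_*)\cdot\bar\lambda}\,\ell_a(z+\lambda,\zeta+\pi\bar\lambda).\tag{9}$$

Suppose $\ell_a\ne0$, and put $c=a-a_*$. Let $f$ be a nonzero coefficient of top degree in $\ell_a$. By (9), $f(z+\lambda)=e^{-\pi c\cdot\bar\lambda}f(z)$. The functions $\partial_jf/f$ are periodic, hence constant by condition 2. So $f=Ce^{b\cdot z}$, and
$$b\cdot\lambda+\pi c\cdot\bar\lambda\in2\pi i\mathbb Z\qquad(\lambda\in\Lambda).$$
Real parts give $b=-\pi\bar c$. Imaginary parts then give $c\in\Lambda^\circ$. By condition 3, $c=0$.

Thus only $\ell=\ell_{a_*}$ is nonzero. Its degree $n$ in $\zeta$ is positive because $K\ne\{0\}$. Let $\ell^{(j)}$ denote its homogeneous parts. By (9), $\ell^{(n)}$ is periodic in $z$, hence independent of $z$.

Fix $\zeta$ with $c'=\nabla\ell^{(n)}(\zeta)\ne0$. By (9), the function $f(z)=\ell^{(n-1)}(z,\zeta)$ satisfies
$$f(z+\lambda)-f(z)=-\pi c'\cdot\bar\lambda.$$
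Its derivatives are periodic, so $f(z)=b\cdot z+\text{const}$. Hence $b\cdot\lambda=-\pi c'\cdot\bar\lambda$ on $\Lambda$, and by real linearity on all of $\mathbb C^d$. This forces $c'=0$, a contradiction. ∎

### 6.3. The frame property

**Step 1: a sampling inequality.** By condition 1 and (F3), there is $T\in(1,2)$ such that $\mathcal G(\varphi,\sqrt t\Lambda)$ is a frame for $1\le t\le T$. For these $t$,
$$\|F\|_t\le C_t\sup_{\lambda\in\Lambda}|F(\lambda)|e^{-\pi t|\lambda|^2/2}\qquad\text{whenever }\|F\|_t<\infty.\tag{10}$$
By scaling, it suffices to check this for $t=1$. If it fails, there are $F_j$ of norm one whose weighted samples tend uniformly to zero. After applying suitable operators $W_\lambda$, each $|F_j|$ is at least $1/2$ somewhere in a fixed compact set. Montel's theorem gives a nonzero limit of finite norm vanishing on $\Lambda$, contrary to (F4).

**Step 2: the kernel.** Suppose that $\mathcal G(g,\Lambda)$ is not a frame. By (F4), the $W_\Lambda$-invariant space
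$$K=\{Bf:\ f\in M^\infty,\ \langle f,\rho(\lambda)g\rangle=0\text{ for all }\lambda\in\Lambda\}$$
is nonzero.

Differentiating the Bargmann kernel $2^{d/4}e^{2\pi y\cdot z-\pi|y|^2-\pi z\cdot z/2}$ shows that
$$\langle f,g\rangle=\sum_{a\in S}\sum_\alpha c_{a,\alpha}\,\partial^\alpha Bf(a).$$
The sum is finite and its coefficients are not all zero. Applying this to $\rho(-\lambda)f$ gives
$$\sum_{a,\alpha}c_{a,\alpha}\,e^{-\pi a\cdot\bar\lambda}\big((\partial-\pi\bar\lambda)^\alpha F\big)(\lambda+a)=0\qquad(F\in K,\ \lambda\in\Lambda).$$
Let $\kappa_0$ be the largest index with $c_{\kappa_0}\ne0$. Solving for the leading term, we get a finite set $J\subset\mathcal I$ with maximum $\kappa_0$ such that
$$\Delta_{\kappa_0}F(\lambda)=\sum_{\kappa\in J\setminus\{\kappa_0\}}m_\kappa(\lambda)\Delta_\kappa F(\lambda),\qquad|m_\kappa(\lambda)|\le Ce^{C|\lambda|}.\tag{11}$$

**Step 3: the matrix.** Let $\mathcal I_k=\{0,\dots,k-1\}^{r+d}\subset\mathcal I$ and $N=k^{r+d}$. By Lemma 9, the vectors $(\Delta_\iota F)_{\iota\in\mathcal I_k}$, $F\in K$, have full rank over the field of meromorphic functions. So there are $F_1,\dots,F_N\in K$ such that $\Phi=(\Delta_\iota F_i)_{\iota,i}$ satisfies $\det\Phi\not\equiv0$. By (7), its entries have finite $\|\cdot\|_t$ for all $t>1$.

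Call $\iota\in\mathcal I_k$ *interior* if $\iota=\kappa_0+(a,\beta)$ for some $(a,\beta)\in\mathcal I$ such that
$$\kappa+(a,\gamma)\in\mathcal I_k\qquad\text{for all }\kappa\in J\text{ and }0\le\gamma\le\beta.$$
Every index farther than a fixed distance from the boundary of the cube is interior. Let $\Phi'$ consist of the rows with non-interior indices. Their number is $N'=O(k^{r+d-1})$.

**Step 4: these rows control the others.** For a polynomial vector $H$, put $b_\iota=\sum_iH_i\Delta_\iota F_i$. We claim that
$$\|b_\iota\|_t\le C\|\Phi'H\|_s\qquad(\iota\in\mathcal I_k,\ 1<s<t\le T),\tag{12}$$
with $C$ independent of $H$. We use induction along $\prec$. The claim is trivial for non-interior indices.

Let $\iota=\kappa_0+(a,\beta)$ be interior. For $\kappa\in J$, Leibniz's rule gives
$$\sum_i\partial^\beta H_i(z)\,\Delta_\kappa F_i(z+a)=\sum_{\gamma\le\beta}(-1)^{|\gamma|}\binom\beta\gamma\,\partial^{\beta-\gamma}b_{\kappa+(a,\gamma)}(z).$$
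Multiply (11) for $F_i$ by $\partial^\beta H_i(\lambda-a)$, sum over $i$, and use this identity at $z=\lambda-a$.

The pair $(\kappa,\gamma)=(\kappa_0,\beta)$ contributes $\pm b_\iota(\lambda-a)$. Every other term is a derivative at $\lambda-a$ of some $b_{\iota'}$ with $\iota'\in\mathcal I_k$ and $\iota'\prec\iota$, multiplied by a coefficient of size $O(e^{C|\lambda|})$.

Choose $s<t'<t''<t$. Apply (10) at level $t''$ to $b_\iota(\cdot-a)$, whose norm is finite because $H$ is polynomial. Together with (7), this gives
$$\|b_\iota\|_t\le C\|b_\iota(\cdot-a)\|_{t''}\le C\max_{\iota'\in\mathcal I_k,\ \iota'\prec\iota}\|b_{\iota'}\|_{t'}.$$
The induction hypothesis proves (12).

Now take $s=(1+T)/2$ and $t=T$. Lemma 8 gives $N'\ge\theta N$, with $\theta$ independent of $k$. This is impossible for large $k$. Hence $\mathcal G(g,\Lambda)$ is a frame.

### 6.4. The conditions hold almost everywhere

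Condition 1 is Theorem 2(a). For the others, write $\Lambda=M\mathbb Z^{2d}$ with $M\in v^{1/(2d)}SL(2d,\mathbb R)$.

For each nonzero $a$ in the countable group $\Gamma$, the condition $\sigma(a,Me_1)\in\mathbb Z$ defines a null set of $M$. This gives condition 3.

If condition 2 fails, the torus carries a nonzero effective divisor. Its Chern class is a nonzero alternating form that is integral on $\Lambda$ and invariant under multiplication by $i$ [BL]. So $M^{-\top}EM^{-1}$ is $i$-invariant for some nonzero integer alternating matrix $E$.

For fixed $E$, this is a real analytic condition on $M$. It does not hold identically, because $SL(2d,\mathbb R)$ acts irreducibly on alternating forms and, for $d\ge2$, the $i$-invariant forms are a proper subspace. It therefore defines a null set. There are only countably many $E$.

Finally, every window $p\varphi$ has $\Gamma=\{0\}$, so a single null set serves for all of them. ∎

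**Remark.** Condition 3 cannot be omitted. If $0\ne a\in\Lambda^\circ$, then $I-\rho(a)$ commutes with $\rho(\Lambda)$ and is not surjective. So $(I-\rho(a))\varphi$ does not generate a frame.

## 7. Proof of Theorem 4

**Part (a).** By (F2), it suffices to prove $\delta(g,\Lambda)\ge\delta(\varphi,\Lambda)$.

First suppose that $G=Bg$ satisfies the growth condition. The family
$$G_{a,b}(z)=e^{\pi bz}G(z-a),\qquad(a,b)\in\mathbb C^2,$$
is holomorphic with values in Fock space. When $b=\bar a$, it is a multiple of $W_aG$. By (D2) and Proposition 6(a), the set
$$\{(a,b):\delta(B^{-1}G_{a,b},\Lambda)\le\delta(g,\Lambda)\}$$
is analytic and contains the totally real plane $b=\bar a$. It is therefore all of $\mathbb C^2$.

As in Wiman–Valiron theory, for $0<\varepsilon<\pi/4$ let $a_\varepsilon$ maximize $|G(z)|e^{-\varepsilon|z|^2}$. Put
$$H_\varepsilon(z)=e^{-2\varepsilon\bar a_\varepsilon z}\,G(z+a_\varepsilon)/G(a_\varepsilon).$$
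This is a multiple of some $G_{a,b}$, and it satisfies $H_\varepsilon(0)=1$ and $|H_\varepsilon(z)|\le e^{\varepsilon|z|^2}$. By the theorems of Montel and Liouville, $H_\varepsilon\to1$ locally uniformly as $\varepsilon\to0$. By dominated convergence, it also converges in Fock space. Now (D3) gives $\delta(\varphi,\Lambda)\le\delta(g,\Lambda)$.

For $g=Re^{-\gamma y^2}$, a dilation reduces to $\gamma=\pi$. If $R$ is an exponential polynomial, so is $Bg$, and the case just proved applies.

If $R$ is rational, use the entire family $w\mapsto e^{2\pi iwy}g(y)$. Its dimension is constant for real $w$. By Proposition 6(a), it is at most $\delta(g,\Lambda)$ for all $w\in\mathbb C$. Taking $w=-in$ and translating by $n$, we get for large $n$
$$\delta\Big(\frac{R(\cdot+n)}{R(n)}\,\varphi,\ \Lambda\Big)\le\delta(g,\Lambda).$$
The quotients $R(y+n)/R(n)$ tend to $1$. They are bounded by a fixed polynomial in $|y|$, since $R$ has no real poles. So these windows tend to $\varphi$ in $L^2$, and (D3) finishes the proof.

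**Part (b).** Put $v=|\Lambda|$ and $m=\lceil1/v\rceil$. Since $1/v$ is not an integer,
$$1<mv<1+v.$$
Take $\Lambda'\subset\Lambda$ of index $m$ as in (D4). The Weierstrass sigma function of $\Lambda'$, multiplied by a suitable $e^{cz^2}$, is a nonzero entire function $G$ that vanishes on $\Lambda'$ and satisfies
$$|G(z)|\le Ce^{\pi|z|^2/(2mv)};$$
see [Pe, GL1].

Since $mv>1$, we have $G=Bg$ for some $g\in L^2$, and $|\langle g,k_z\rangle|$ has Gaussian decay. The formula $g=\int\langle g,k_z\rangle k_z\,dz$ shows that $g$ and $\hat g$ have Gaussian decay.

Because $G$ vanishes on $\Lambda'$, the spaces $V(g,\Lambda')$ and $V(\varphi,\Lambda')$ are orthogonal. Hence
$$\delta(g,\Lambda')+\delta(\varphi,\Lambda')\le mv.$$
By (F2) and (D1), $\delta(\varphi,\Lambda')=1$. By (D4),
$$\delta(g,\Lambda)\le\delta(g,\Lambda')\le mv-1<v.$$
So $\mathcal G(g,\Lambda)$ is incomplete. ∎

## 8. Open questions

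The proof does not describe the exceptional lattices in Theorem 2(a) explicitly. We also do not know whether every nonzero Schwartz function generates a frame on almost every lattice of covolume less than one.
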